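\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\hg}{\mathfrak{h}} \nc{\ngo}{\mathfrak{n}}
\nc{\mg}{\mathfrak{m}} \nc{\tg}{\mathfrak{t}} \nc{\lgo}{\mathfrak{l}}
\nc{\pg}{\mathfrak{p}} \nc{\sog}{\mathfrak{so}} \nc{\sug}{\mathfrak{su}}
\nc{\slg}{\mathfrak{sl}}
\nc{\pca}{\mathcal{P}} \nc{\mca}{\mathcal{M}} \nc{\eca}{\mathcal{E}}
\nc{\fca}{\mathcal{F}} \nc{\uca}{\mathcal{U}} \nc{\bca}{\mathcal{B}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\ZZ}{\mathbb{Z}}
\nc{\SO}{\mathrm{SO}} \nc{\Or}{\mathrm{O}} \nc{\Sl}{\mathrm{SL}} \nc{\Gl}{\mathrm{GL}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\ep}{\varepsilon} \nc{\vp}{\varphi}
\nc{\ad}{\operatorname{ad}} \nc{\tr}{\operatorname{tr}}
\nc{\Der}{\operatorname{Der}} \nc{\rank}{\operatorname{rank}}
\nc{\Diag}{\operatorname{Diag}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
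\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Curvature homogeneous manifolds]{On the problems of Gromov and Singer for curvature homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of M. Gromov predicts that the metrics on a compact manifold which have one prescribed curvature tensor at every point form a finite-dimensional moduli space. We disprove it in every dimension $n\geq 4$ by letting a Lie bracket vary along the manifold. Two classes of examples are worked out: deformations of left-invariant metrics on compact Lie groups, and metrics on tori and other almost abelian solvmanifolds. In the second class the first $n-4$ covariant derivatives of the curvature are prescribed as well, and yet the metrics are not locally homogeneous. In the opposite direction, we prove that $n+4\log_3n$ derivatives always force local homogeneity. The optimal order in Singer's theorem is therefore asymptotic to the dimension.
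\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Two connected Riemannian manifolds $M$ and $M'$ have the {\it same curvature up to order $k$} if for all $p\in M$ and $q\in M'$ there is a linear isometry $h:T_pM\longrightarrow T_qM'$ such that
\begin{equation}\label{CH}
h^*(\nabla^jR')_q=(\nabla^jR)_p, \qquad j=0,\dots,k.
\end{equation}
When this holds with $M'=M$, one says that $M$ is {\it curvature homogeneous up to order $k$}, or just {\it curvature homogeneous} if $k=0$. When it holds with $M'$ homogeneous, $M'$ is called a {\it model} for $M$. These notions go back to I. M. Singer \cite{Sng}, who proved that curvature homogeneity up to a high enough order, depending only on the dimension, implies local homogeneity. Order zero does not suffice, as shown by Sekigawa and Takagi (see \cite{Tkg,Skg}). We refer to \cite{BKV,Glk,VrdZll} for accounts of the subject. This paper deals with two problems on the size of the gap between the two conditions.

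The first one is {\it Gromov's conjecture} (see \cite{TrcVnh,BKV}): on a compact manifold, the curvature homogeneous metrics with a given curvature tensor form a finite-dimensional space modulo diffeomorphisms. Compactness is essential. Kowalski, Tricerri and Vanhecke \cite{KTV1,KTV2} found noncompact families depending on arbitrary functions, some of them with a solvable Lie group as a model. Compact examples which are not locally homogeneous have been much harder to find, the classical ones being the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM}.

The second one is {\it Singer's problem}: how large is the least integer $s(n)$ such that every $n$-manifold which is curvature homogeneous up to order $s(n)$ is locally homogeneous? Singer's proof gives $s(n)\leq n(n-1)/2$, and Gromov \cite[p.~165]{Grm} stated a bound which gives $s(n)<3n/2$. It is known that $s(3)=s(4)=1$ (see \cite{Skg,SSV}). As far as we know, no lower bound better than $s(n)\geq 1$ was available in any dimension, and it has been asked whether order one is always enough (see \cite{GlkNkc,Glk}, where it is shown that no fixed order works for indefinite metrics).

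Our starting point is the method used by Lauret and Will \cite{LW} to study the symplectic curvature flow. They keep a Euclidean vector space fixed and put all the geometry into a varying Lie bracket. For a Lie algebra with an abelian ideal of codimension one, the bracket $\mu_A$ is encoded by a single matrix $A$, the curvature is a polynomial in $A$, a solution to the flow is a curve $A(t)$, and compact quotients are detected by $e^A$. We also work with curves $\mu_{A(t)}$, but we take $t$ to be a coordinate on the manifold itself, transverse to the ideal. If $A(t)$ moves in a direction which the first $k$ derivatives of the curvature do not detect, then the resulting metric is curvature homogeneous up to order $k$, however the motion is parameterized.

In the statements below, an {\it infinite-dimensional family} on $M$ is a family of real analytic metrics, no two of which have isometric open subsets, depending continuously (in the $C^\infty$ topology) on a parameter in a nonempty open subset of an infinite-dimensional Banach space. The space of isometry classes of metrics on a compact manifold is Hausdorff (see \cite{Ebn}), so such a family embeds cubes of every dimension in it.

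\subsection{Compact Lie groups}
In Section \ref{compact-sec} we take the ideal to be $\sog(m+1)$. This shows that Gromov's conjecture fails even for deformations of a compact homogeneous space, and even if any fixed number of derivatives of the curvature are prescribed.

\begin{theorem}\label{main1}
For each $m\geq 3$, the Lie group $S^1\times\SO(m+1)$ admits a left-invariant metric $g_0$ and an infinite-dimensional family $\{g_f\}$ such that:
\begin{itemize}
\item[(i)] Every $g_f$ has the same curvature as $g_0$ up to order $m-3$.
\item[(ii)] No $g_f$ is locally homogeneous.
\item[(iii)] Every $g_f$ is joined to $g_0$ by a path of metrics which, apart from $g_0$, lies in the family.
\end{itemize}
\end{theorem}

\subsection{Almost abelian solvmanifolds}
An abelian ideal gives much smaller dimensions, at the price of a closing condition which is solved in Section \ref{aa-sec}.

\begin{theorem}\label{main2}
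For each $n\geq 4$, there exist a unimodular almost abelian Lie group $G$ of dimension $n$, endowed with a left-invariant metric of holonomy $\SO(n)$, and an infinite-dimensional family $\{g_f\}$ on the torus $T^n$ such that:
\begin{itemize}
\item[(i)] Every $g_f$ has the same curvature as $G$ up to order $n-4$.
\item[(ii)] For every $g_f$ the function $|\nabla^{n-3}R|$ is nonconstant. In particular, $g_f$ is not locally homogeneous.
\end{itemize}
The same holds with $T^n$ replaced by the mapping torus of any $B\in\Sl_{n-1}(\ZZ)$ whose eigenvalues are simple and lie off the negative real axis.
\end{theorem}

Gromov's conjecture is thus false in every dimension $n\geq 4$. Our examples say nothing about dimension $3$ or about simply connected compact manifolds.

\begin{remark}
The closest earlier constructions are those in \cite{KTV1,KTV2}, where coframes twisted by a matrix depending on one coordinate already appear, and that of Meusers \cite{Msr}. He found solvable Lie groups with arbitrarily large Singer invariant (see Section \ref{prelim}), and non-isometric homogeneous spaces with the same curvature up to a high order. The models $G$ above are of this kind, and we claim no novelty for that homogeneous phenomenon.
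\end{remark}

\subsection{The order in Singer's theorem}
We prove in Section \ref{singer-sec} that the order reached in Theorem \ref{main2} is optimal up to a logarithmic term.

\begin{theorem}\label{main3}
For every $n\geq 4$,
$$
n-3\;\leq\; s(n)\;\leq\; n+4\log_3n.
$$
Moreover, the Singer invariant of any locally homogeneous Riemannian $n$-manifold is less than $n+4\log_3n$.
\end{theorem}

Singer's argument bounds $s(n)$ by the length of a chain of subalgebras of $\sog(n)$. Arbitrary chains can have length about $5n/4$ (see \cite{BLS}), so the upper bound needs a geometric input. We use the Ricci identities to show that, after the first $4\log_3n$ steps, the rank along Singer's chain drops at least once in every two steps.

\section{Preliminaries and notation}\label{prelim}

Let $V$ be a Euclidean vector space. A dot denotes the natural action of $\Or(V)$ and of $\sog(V)$ on tensors, and $S(A):=\tfrac12(A+A^t)$ is the symmetric part of an operator. Our conventions are $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\iota_u\nabla T=\nabla_uT$, where $\iota_u$ is insertion in the first slot.

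Given a connected Riemannian manifold $M$ and $p\in M$, we set $V=T_pM$, $R_j:=(\nabla^jR)_p$ and
\begin{equation}\label{chain}
\ggo_{-1}:=\sog(V), \qquad \ggo_j:=\{X\in\sog(V): X\cdot R_0=\dots=X\cdot R_j=0\}.
\end{equation}
This is a decreasing chain of Lie algebras of compact groups. The least $j\geq 0$ with $\ggo_j=\ggo_{j+1}$ is the {\it Singer invariant}.

\begin{theorem}\label{singer}\cite{Sng,NclTrc}
If $M$ is curvature homogeneous up to order $j+1$ and $\ggo_j=\ggo_{j+1}$ for some $j\geq 0$, then $M$ is locally homogeneous.
\end{theorem}

Let $\{\ep_1,\dots,\ep_m\}$ be the canonical basis of $\RR^m$. We denote by $H_i\subset\Or(m)$ the subgroup fixing $\ep_1,\dots,\ep_i$, and we define $Z_i\in\sog(m)$, $1\leq i\leq m-1$, by
$$
Z_i\ep_i=\ep_{i+1}, \qquad Z_i\ep_{i+1}=-\ep_i, \qquad Z_i\ep_l=0 \quad (l\ne i,i+1).
$$

\begin{lemma}\label{frenet}
Let $T$ be an $H_i$-invariant vector in a representation of $\Or(m)$, where $1\leq i\leq m-1$.
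\begin{itemize}
\item[(i)] $Z_l\cdot T$ is $H_i$-invariant for $l<i$, is $H_{i+1}$-invariant for $l=i$, and vanishes for $l>i$.
\item[(ii)] If $i\leq m-2$, then $Z_{i+1}\cdot Z_i\cdot T=h\cdot Z_i\cdot T$ for some $h\in H_i$.
\item[(iii)] If $i=m-1$, then the reflection which generates $H_{m-1}$ sends $Z_{m-1}\cdot T$ to its negative.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $Z_l$ commutes with $H_{l+1}$ and belongs to the Lie algebra of $H_{l-1}$, which gives (i). If $h$ interchanges $\ep_{i+1}$ and $\ep_{i+2}$, then $[Z_{i+1},Z_i]=hZ_ih^{-1}$, and (ii) follows since $Z_{i+1}\cdot T=0$. The reflection in (iii) conjugates $Z_{m-1}$ to $-Z_{m-1}$.
\end{proof}

Our families will be parameterized as follows. Let $\fca$ be the Banach space of $1$-periodic functions $f:\RR\longrightarrow\RR$ which extend to bounded holomorphic functions on the strip $|\operatorname{Im}t|<1$ and satisfy $\int_0^1f\,dt=\int_0^1f\sin(2\pi t)\,dt=0$, with the supremum norm on the strip. Consider the nonempty open subset
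$$
\uca:=\left\{f\in\fca : \|f\|<1, \quad \int_0^1f\cos(2\pi t)\,dt>0, \quad \int_0^1f\sin(4\pi t)\,dt>0\right\}.
$$
Note that $cf\in\uca$ for all $f\in\uca$ and $0<c\leq 1$.

\begin{lemma}\label{slice}
If $f,\tilde f\in\uca$ and $f(t)=\tilde f(\pm t+t_0)+c$ for all $t$ and some constants $t_0,c$, then $f=\tilde f$.
\end{lemma}

\begin{proof}
Integration gives $c=0$. The Fourier coefficients of index $\pm1$ of both functions are positive, so $t_0\in\ZZ$. The minus sign is excluded by the coefficient of $\sin(4\pi t)$.
\end{proof}

\section{Curves of Lie brackets}\label{curves}

We fix a Lie algebra $\ngo$ with an inner product, and the Euclidean space $V:=\RR e_0\oplus\ngo$, where $e_0$ is a unit vector orthogonal to $\ngo$ with dual form $e^0$. Operators on $\ngo$ are extended to $V$ by zero, and automorphisms by fixing $e_0$. Each $A\in\Der(\ngo)$ defines a Lie bracket $\mu_A$ on $V$ by
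$$
\mu_A(e_0,X)=AX, \qquad \mu_A(X,Y)=[X,Y], \qquad\forall X,Y\in\ngo.
$$
Let $G_A$ be the corresponding simply connected Lie group, with its left-invariant metric. For abelian $\ngo$ this is the setting of \cite[Section 4]{LW}.

Now let $A:\RR\longrightarrow\Der(\ngo)$ be a smooth curve. We say that a Riemannian manifold $M$ is {\it of type $A(t)$} if it has a function $t$ and an orthonormal frame, written as a linear map $u\mapsto E_u$ from $V$ to vector fields, such that
\begin{equation}\label{type}
E_u(t)=e^0(u), \qquad [E_u,E_w]=E_{\mu_{A(t)}(u,w)}, \qquad\forall u,w\in V.
\end{equation}
If the curve is $1$-periodic, $t$ is allowed to take values in $\RR/\ZZ$. The group $G_A$ is of constant type $A$. Tensor fields on $M$ will be identified, by means of the frame, with functions taking values in tensors on $V$.

By the Koszul formula, $\nabla_{E_u}E_w=E_{\Lambda_{A(t)}(u)w}$, where $\Lambda_A:V\longrightarrow\sog(V)$ is the Levi-Civita connection of $G_A$. If $\nabla^\ngo$ denotes that of $\ngo$, then
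\begin{equation}\label{LC}
\begin{array}{c}
\Lambda_A(e_0)=A-S(A), \qquad \Lambda_A(X)e_0=-S(A)X, \\[4pt]
\Lambda_A(X)Y=\nabla^\ngo_XY+\la S(A)X,Y\ra e_0.
\end{array}
\end{equation}

\subsection{Admissible derivations}
Assume that $\Or(m)$, $m\geq 3$, acts on $\ngo$ by orthogonal automorphisms. We keep the notation $Z_i$ for the induced skew-symmetric derivations. A derivation $D\in\Der(\ngo)$ will be called {\it admissible} if
$$
D \mbox{ commutes with } H_1=\Or(m-1), \qquad\mbox{and}\qquad [Z_1,S(D)]\ne 0.
$$
Given such a $D$, constants $c_1,\dots,c_{m-2}>0$ and a smooth function $\kappa(t)$, we consider the curve
\begin{equation}\label{At}
A(t)=D+K(t), \qquad K(t):=c_1Z_1+\dots+c_{m-2}Z_{m-2}+\kappa(t)Z_{m-1}.
\end{equation}
One may think of $K(t)$ as the Frenet matrix of a curve in the sphere $S^{m-1}$. Each covariant derivative of $R$ detects one more of its entries.

\begin{proposition}\label{jets}
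Let $M$ be of type $A(t)$, with $A(t)$ as in \eqref{At}.
\begin{itemize}
\item[(i)] For $0\leq j\leq m-3$, the tensor $\nabla^jR$ is constant in the frame and does not depend on $\kappa$.
\item[(ii)] $|\nabla^{m-2}R|^2=a+b\,\kappa(t)^2$, where $a\geq 0$ and $b>0$ are constants which do not depend on $\kappa$.
\end{itemize}
\end{proposition}

\begin{proof}
The tensor $\Lambda:=\Lambda_D$ is $H_1$-invariant, and by \eqref{LC},
$$
\Lambda_{A(t)}(u)=\Lambda(u)+e^0(u)K(t).
$$
Thus $\Lambda_{A(t)}(X)$ is constant for $X\in\ngo$, and $\Lambda_{A(t)}(e_0)$ is constant along $E_X$. No derivative of $\kappa$ therefore enters the curvature, which equals
$$
R(u,w)=[\Lambda_{A(t)}(u),\Lambda_{A(t)}(w)]-\Lambda_{A(t)}(\mu_{A(t)}(u,w)).
$$
If $R_D$ is the curvature tensor of $G_D$, which is $H_1$-invariant, this says that $R(X,Y)=R_D(X,Y)$ and $R(e_0,X)=R_D(e_0,X)+[K,\Lambda(X)]-\Lambda(KX)$. By Lemma \ref{frenet}, (i),
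\begin{equation}\label{R0}
R=R_D+e^0\wedge(K\cdot\Lambda)=R_D+c_1Z_1\cdot(e^0\wedge\Lambda).
\end{equation}
The last term is nonzero, since $(Z_1\cdot\Lambda)(X)e_0=-[Z_1,S(D)]X$.

We prove by induction on $j=0,\dots,m-3$ the following assertion:
\begin{quote}
$\nabla^jR$ is constant, independent of $\kappa$ and $H_{j+2}$-invariant, and $Z_{j+2}\cdot\nabla^jR\ne 0$.
\end{quote}
For $j=0$ it follows from \eqref{R0} and Lemma \ref{frenet}, (i) and (ii). Assume that it holds for some $j\leq m-3$. As $\nabla^jR$ is constant, $\nabla_{E_u}\nabla^jR=\Lambda_{A(t)}(u)\cdot\nabla^jR$. Writing $c_{m-1}$ for $\kappa(t)$ and using Lemma \ref{frenet}, (i), we obtain
\begin{equation}\label{Rj}
\nabla^{j+1}R=T_j+c_{j+2}\,Z_{j+2}\cdot(e^0\otimes\nabla^jR),
\end{equation}
where $T_j$ is defined by
$$
\iota_uT_j=\Big(\Lambda(u)+e^0(u)\sum_{l\leq j+1}c_lZ_l\Big)\cdot\nabla^jR.
$$
The tensor $T_j$ is constant, independent of $\kappa$ and $H_{j+2}$-invariant. If $j<m-3$, then $c_{j+2}$ is a positive constant, and the assertion for $j+1$ follows from \eqref{Rj} and Lemma \ref{frenet}, (i) and (ii). This proves part (i).

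For $j=m-3$, formula \eqref{Rj} reads $\nabla^{m-2}R=T_{m-3}+\kappa(t)T'$, where $T'\ne 0$ is constant and independent of $\kappa$. The reflection in $H_{m-1}$ fixes $T_{m-3}$ and changes the sign of $T'$, by Lemma \ref{frenet}, (iii). These two tensors are therefore orthogonal, and part (ii) follows.
\end{proof}

\begin{corollary}\label{noniso}
Let $M$, $\widetilde M$ be manifolds of type \eqref{At} with the same $D,c_1,\dots,c_{m-2}$, and with positive, nonconstant, real analytic functions $\kappa$, $\tilde\kappa$. If they have isometric open subsets, then $\kappa(t)=\tilde\kappa(\pm t+t_0)$ for some $t_0$ and all $t\in\RR$.
\end{corollary}

\begin{proof}
A local isometry $\vp$ satisfies $\tilde\kappa(\tilde t\circ\vp)=\kappa(t)$ by Proposition \ref{jets}, (ii). Near a point of its domain where $\kappa'(t)\ne 0$, we also have $\tilde\kappa'(\tilde t\circ\vp)\ne 0$, and so $\tilde t\circ\vp$ is a function of $t$. Both functions have gradients of unit length, hence $\tilde t\circ\vp=\pm t+t_0$. The identity thus holds on an interval, and everywhere by analyticity.
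\end{proof}

\section{Compact Lie groups}\label{compact-sec}

A periodic curve of inner derivations of a compact Lie algebra can always be realized on a compact manifold. It is therefore enough to find an admissible inner derivation.

Let $\ngo=\sog(m+1)$ act on $\RR\ep_0\oplus\RR^m$, and let $\Or(m)$ act on $\ngo$ by conjugation. Consider the bi-invariant inner product for which the elementary rotations are orthonormal, and the orthogonal decomposition $\ngo=\sog(m)\oplus\pg$. We endow $\ngo$ with the $\Or(m)$-invariant inner product obtained by doubling this one on $\sog(m)$. Let $Z_0\in\pg$ be the elementary rotation taking $\ep_0$ to $\ep_1$.

\begin{lemma}\label{adm}
The derivation $D=\ad{Z_0}$ is admissible.
\end{lemma}

\begin{proof}
The group $H_1$ fixes $Z_0$. The element $Y:=[Z_1,Z_0]$ is a unit vector in $\pg$, and $DZ_1=-Y$, $DY=Z_1$. Hence
$$
\la DZ_1,Y\ra+\la Z_1,DY\ra=-1+2\ne 0,
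$$
that is, $S(D)\ne 0$. Since $Y$ is $\Or(m)$-conjugate to $Z_0$, we conclude that $[\ad{Z_1},S(D)]=S(\ad{Y})\ne 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $f\in\uca\cup\{0\}$, set
$$
Y_f(t):=Z_0+Z_1+\dots+Z_{m-2}+(1+f(t))Z_{m-1}\in\sog(m+1).
$$
On $\RR/\ZZ\times\SO(m+1)$, let $E_X$ be the left-invariant vector field defined by $X\in\ngo$, and let $E_{e_0}:=\partial_t+E_{Y_f(t)}$. Denote by $g_f$ the metric for which this frame is orthonormal. It is real analytic, it depends continuously on $f$, and $g_0$ is left-invariant.

Since $[E_{e_0},E_X]=E_{[Y_f(t),X]}$, the metric $g_f$ is of type $\ad{Y_f(t)}$. By Lemma \ref{adm}, this curve has the form \eqref{At}, with $c_i=1$ and $\kappa=1+f>0$. Parts (i) and (ii) now follow from Proposition \ref{jets}. No two metrics $g_f$, $f\in\uca$, have isometric open subsets, by Corollary \ref{noniso} and Lemma \ref{slice}. The path in (iii) is $g_{cf}$, $0\leq c\leq 1$.
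\end{proof}

\begin{example}
By taking $m=3$ and passing to a double cover, one obtains a left-invariant metric on $S^1\times S^3\times S^3$ which can be deformed with an arbitrary periodic function without changing its curvature tensor.
\end{example}

\section{Almost abelian solvmanifolds}\label{aa-sec}

In this section $\ngo=\RR^m$ is abelian, with the standard action of $\Or(m)$, and $n=m+1\geq 4$. For any $r>0$, the traceless matrix
$$
D:=r\Diag(1-m,1,\dots,1)=rI-rm\,\ep_1\ep_1^t
$$
is admissible. For $c=(c_1,\dots,c_{m-1})\in\RR_{>0}^{m-1}$ and $f\in\fca$, we write
$$
A_c:=D+c_1Z_1+\dots+c_{m-1}Z_{m-1}, \qquad A_{c,f}(t):=A_c+f(t)Z_{m-1}.
$$

\begin{lemma}\label{hol}
The group $G_{A_c}$ is unimodular and has holonomy $\SO(n)$.
\end{lemma}

\begin{proof}
We have $\tr{A_c}=0$ and $S(A_c)=D$. It follows from \eqref{LC} that, for $X,Y,Y'\in\ngo$,
$$
R(X,Y)Y'=\la DX,Y'\ra DY-\la DY,Y'\ra DX,
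$$
and that $R(X,e_0)e_0=([A_c,D]-D^2)X$. As $D$ is invertible, the operators $R(X,Y)$ span $\sog(\ngo)$. As $\tr([A_c,D]-D^2)<0$, some $R(X,e_0)$ lies outside $\sog(\ngo)$, which is a maximal subalgebra of $\sog(V)$.
\end{proof}

\subsection{Prescribing the spectrum}
The matrix $A_c-rI$ has the tridiagonal form used by Schwarz \cite{Sch} in stability theory. Expanding along the first row, one finds that its characteristic polynomial is $q_1+rm\,q_2$, where
\begin{equation}\label{routh}
q_{m+1}=1, \qquad q_m=x, \qquad q_i=xq_{i+1}+c_i^2q_{i+2} \quad (1\leq i\leq m-1).
\end{equation}
We need the Routh--Hurwitz criterion in the following form (see \cite{Wll,Sch}): a real polynomial $x^m+bx^{m-1}+\cdots$ has all its roots in the open left half-plane if and only if $b>0$ and it equals $q_1+bq_2$ for some $c\in\RR_{>0}^{m-1}$.

\begin{lemma}\label{spec}
The map $c\mapsto\det(xI-A_c)$ is a diffeomorphism from $\RR_{>0}^{m-1}$ onto the set of real monic polynomials of degree $m$ whose roots add up to zero and have real part less than $r$.
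\end{lemma}

\begin{proof}
The criterion with $b=rm$ identifies the image. The polynomials $q_1$ and $q_2$ have opposite parities, so both are determined linearly by $q_1+rm\,q_2$. The numbers $c_i^2$ are then recovered, as rational functions of the coefficients, by the Euclidean algorithm \eqref{routh}. This provides a smooth inverse.
\end{proof}

\subsection{Compact quotients}
Let $\Phi=\Phi_{c,f}:\RR\longrightarrow\Sl_m(\RR)$ be the solution to
$$
\Phi'=\Phi A_{c,f}(t), \qquad \Phi(0)=I.
$$
By periodicity, $\Phi(t+1)=\Phi(1)\Phi(t)$. The mapping torus of $B\in\Sl_m(\ZZ)$ is the compact manifold
$$
M_B:=(\RR\times\RR^m/\ZZ^m)\,/\,(t,x)\sim(t+1,Bx).
$$
The next lemma extends the usual lattice criterion (see \cite[Section 4.5]{LW}), with $\Phi(1)$ in the role of $e^A$.

\begin{lemma}\label{quot}
If $C\Phi_{c,f}(1)C^{-1}=B$ for some $C\in\Gl_m(\RR)$, then $M_B$ admits a real analytic metric of type $A_{c,f}(t)$, which depends continuously on $(c,f,C)$.
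\end{lemma}

\begin{proof}
On $\RR\times\RR^m$, the frame $E_{e_0}:=\partial_t$, $E_X:=(0,C\Phi(t)X)$ satisfies \eqref{type} and is invariant under translations of $\RR^m$. It is also invariant under $(t,x)\mapsto(t+1,Bx)$, because $C\Phi(t+1)=BC\Phi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $B\in\Sl_m(\ZZ)$ have simple eigenvalues, none of them a negative real number. Their principal logarithms $\lambda_1,\dots,\lambda_m$ are distinct, add up to zero and are permuted by complex conjugation. Fix $r>0$ larger than their real parts. By Lemma \ref{spec}, there is a $c^0$ such that $A_{c^0}$ has eigenvalues $\lambda_1,\dots,\lambda_m$.

Consider the smooth map
$$
\chi(c,f):=\det(xI-\Phi_{c,f}(1)),
$$
from $\RR_{>0}^{m-1}\times\fca$ to the $(m-1)$-dimensional affine space of real monic polynomials of degree $m$ with constant term $(-1)^m$. Since $\Phi_{c,0}(1)=e^{A_c}$, the map $\chi(\cdot,0)$ is the diffeomorphism of Lemma \ref{spec} followed by exponentiation of the roots. The latter is a local diffeomorphism at any polynomial whose roots have distinct exponentials. By the implicit function theorem, there is a smooth map $f\mapsto c(f)$, defined near $0\in\fca$, such that $c(0)=c^0$ and
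$$
\chi(c(f),f)=\det(xI-B).
$$
As the eigenvalues are simple, $\Phi_{c(f),f}(1)$ is conjugate to $B$ in $\Gl_m(\RR)$. The projection of $\Gl_m(\RR)$ onto a conjugacy class has local sections, so the conjugating matrix can be chosen to depend continuously on $f$ near $0$. Lemma \ref{quot} thus gives a continuous family of metrics $g_f$ on $M_B$, of type \eqref{At} with $\kappa=c_{m-1}(f)+f$. We restrict $f$ to the nonempty open set $\uca_\delta:=\{f\in\uca:\|f\|<\delta\}$, with $\delta$ so small that $g_f$ is defined and $\kappa>0$.

It remains to make the curvature independent of $f$. Choose $f_0\in\uca_\delta$ at which the differential of
$$
\uca_\delta\longrightarrow\RR^{m-2}, \qquad f\mapsto(c_1(f),\dots,c_{m-2}(f)),
$$
has maximal rank. The rank is constant near $f_0$, so the level set through $f_0$ is locally a submanifold of codimension at most $m-2$. It therefore contains a subset $\bca$ homeomorphic to an open ball in an infinite-dimensional Banach space.

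Let $G:=G_{A_{c(f_0)}}$ (see Lemma \ref{hol}). Since $m-3=n-4$, Proposition \ref{jets} shows that the metrics $g_f$, $f\in\bca$, satisfy (i) and (ii). No two of them have isometric open subsets, by Corollary \ref{noniso} and Lemma \ref{slice}. This proves the theorem for $M_B$.

Finally, the companion matrix $B$ of $x^m+(-1)^m$ belongs to $\Sl_m(\ZZ)$, and its eigenvalues are distinct roots of unity different from $-1$. Since $B^{2m}=I$, the manifold $M_B$ is covered by $T^n$, and we pull the family back.
\end{proof}

\begin{example}
In dimension $4$, with $r=1$, the curve is
$$
A_{c,f}(t)=\left[\begin{matrix} -2&-c_1&0\\ c_1&1&-c_2-f(t)\\ 0&c_2+f(t)&1\end{matrix}\right].
$$
For the torus one starts from the eigenvalues $0,\pm\theta\sqrt{-1}$, where $\theta=2\pi/3$. They correspond to $c_1^2=(8+2\theta^2)/3$ and $c_2^2=(1+\theta^2)/3$. By \cite{SSV}, the order in Theorem \ref{main2} cannot be improved in this dimension.
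\end{example}

\section{The order in Singer's theorem}\label{singer-sec}

We now consider an arbitrary $n$-manifold $M$ which is curvature homogeneous up to order $k$, and the chain \eqref{chain} at a point $p$.

\subsection{Curvature derivatives as polynomials}
Let $W=(V^*)^{\otimes 4}$ and let $\pca_d$ be the space of homogeneous polynomial maps $V\longrightarrow W$ of degree $d$. It is an orthogonal representation of $\Or(V)$, and the directional derivatives $\partial_u$ satisfy
\begin{equation}\label{comm}
\partial_u(X\cdot F)=X\cdot\partial_uF-\partial_{Xu}F, \qquad\forall X\in\sog(V),\; F\in\pca_d.
\end{equation}
We define
$$
P_j(x):=\tfrac{1}{j!}R_j(x,\dots,x;\cdot,\cdot,\cdot,\cdot), \qquad \mca_j:=\ggo_{j-1}\cdot P_j\subset\pca_j.
$$

\begin{lemma}\label{closed}
For every $j\geq 0$, the stabilizer of $P_j$ in $\ggo_{j-1}$ is $\ggo_j$, so $\dim\mca_j=\dim\ggo_{j-1}-\dim\ggo_j$. If $j\leq k$, then $\partial_u\mca_{j+1}\subset\mca_j$ for all $u\in V$.
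\end{lemma}

\begin{proof}
By the Ricci identities, $R_j$ differs from its symmetrization in the first $j$ slots by an $\Or(V)$-equivariant polynomial in $R_0,\dots,R_{j-2}$. This difference is annihilated by $\ggo_{j-1}$. For $X\in\ggo_{j-1}$, the tensor $X\cdot R_j$ is therefore symmetric in those slots and is the polarization of $X\cdot P_j$. This gives the first assertion. Note that $\iota_u$ corresponds to $\partial_u$ under polarization.

Parallel transport of $(R,\dots,\nabla^kR)$ back to $p$, along the geodesic with initial velocity $u$, gives a smooth curve in the compact orbit $\Or(V)\cdot(R_0,\dots,R_k)$. By differentiating it, we obtain $\Theta_u\in\sog(V)$ such that $\iota_uR_{i+1}=\Theta_u\cdot R_i$ for all $i\leq k$. Given $X\in\ggo_j$, set $Y:=[X,\Theta_u]-\Theta_{Xu}$. Then
$$
\iota_u(X\cdot R_{i+1})=X\cdot\iota_uR_{i+1}-\iota_{Xu}R_{i+1}=Y\cdot R_i, \qquad 0\leq i\leq j.
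$$
The cases $i<j$ show that $Y\in\ggo_{j-1}$, and the case $i=j$ then gives $\partial_u(X\cdot P_{j+1})=Y\cdot P_j\in\mca_j$.
\end{proof}

\subsection{Subalgebras of equal rank}
The following algebraic lemma is the main step. In the language of $G$-structures, the space $\eca$ is the first prolongation of $\ggo\cdot P$.

\begin{lemma}\label{key}
Let $\hg\subset\ggo\subset\sog(V)$ be Lie algebras of compact groups, and let $\tg\subset\hg$ be a maximal abelian subalgebra of $\ggo$. Assume that $\hg$ is the stabilizer in $\ggo$ of some $P\in\pca_d$, and consider the $\hg$-module
$$
\eca:=\{Q\in\pca_{d+1}:\partial_uQ\in\ggo\cdot P \quad\forall u\in V\}.
$$
If some element of $\eca$ is annihilated by $\tg$ but not by $\hg$, then there exist a nonzero $Q\in\eca$ and linear coordinates on $V\otimes\CC$ such that $Q$ has degree at most $2$ in each coordinate.
\end{lemma}

\begin{proof}
We complexify all spaces without changing notation. Let $V_\lambda$ be the weight spaces of $\tg$ in $V$, and let $\ggo_\alpha=\CC X_\alpha$ be the root spaces of $\ggo$. Then $\ggo=\hg\oplus\mg$, where the $\hg$-module $\mg$ is the sum of the root spaces not contained in $\hg$. We write $F_X:=X\cdot P$. Each $Q\in\eca$ determines a unique linear map $\sigma_Q:V\longrightarrow\mg$ such that
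$$
\partial_uQ=F_{\sigma_Q(u)}, \qquad\forall u\in V,
$$
and $Q\mapsto\sigma_Q$ is $\hg$-equivariant by \eqref{comm}.

\smallskip\noindent{\it Step 1: choice of $Q$.} The element given in the hypothesis is not annihilated by $X_\beta$ for some root $\beta$ of $\hg$. Let $\lgo:=\tg\oplus\ggo_\beta\oplus\ggo_{-\beta}$, whose real form is the sum of $\sug(2)$ and a center. Under this real form, the given element generates a real module on which the center acts trivially. Each irreducible summand has a nonzero vector annihilated by $\tg$, and at least one summand is nontrivial. Its complexification $U\subset\eca$ is an irreducible $\lgo$-module, stable under complex conjugation, with weights in $\ZZ\beta$ and $\dim U\geq 3$. We take $Q\in U$ to be a nonzero real vector of weight zero.

Since $\sigma_Q$ commutes with $\tg$, we can write $\sigma_Q(u)=\sum_{\alpha\in\Gamma}x_\alpha(u)X_\alpha$. Here $\Gamma$ is a set of roots of $\mg$, and $x_\alpha$ is a nonzero linear form which vanishes on all weight spaces other than $V_\alpha$. As $Q$ is real, $\Gamma=-\Gamma$. Thus $Q$ is a polynomial in the linearly independent forms $x_\alpha$, and
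\begin{equation}\label{dQ}
\frac{\partial Q}{\partial x_\alpha}=X_\alpha\cdot P, \qquad\forall\alpha\in\Gamma.
\end{equation}
From now on we fix $\alpha\in\Gamma$, and we show that $Q$ has degree at most $2$ in $x_\alpha$.

\smallskip\noindent{\it Step 2: a symmetry.} Consider the $\lgo$-modules
$$
\mg^\pm:=\bigoplus_{i\in\ZZ}\ggo_{\pm\alpha+i\beta}, \qquad V^\pm:=\bigoplus_{i\in\ZZ}V_{\pm\alpha+i\beta}, \qquad V^0:=\bigoplus_{i\in\ZZ}V_{i\beta}.
$$
The root strings $\mg^\pm$ are irreducible and contained in $\mg$, and $\mg$ has no weights in $\ZZ\beta$. Hence $\sigma_q(V^0)=0$ and $\sigma_q(V^\pm)\subset\mg^\pm$ for all $q\in U$. The spaces $\sigma_q(V^\pm)$, $q\in U$, span a nonzero submodule of $\mg^\pm$, and so they span $\mg^\pm$. For $X\in\mg^\pm$, the polynomial $F_X$ is therefore a sum of derivatives of elements of $U$, and consequently $\partial_vF_X=0$ for all $v\in V^0$.

If $X\in\mg^+$ and $Y\in\mg^-$, then $[X,Y]\in\lgo\subset\hg$, so $X\cdot F_Y=Y\cdot F_X$. Applying $\partial_v$ and using \eqref{comm}, we obtain
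\begin{equation}\label{sym}
\partial_{Xv}F_Y=\partial_{Yv}F_X, \qquad\forall X\in\mg^+,\; Y\in\mg^-,\; v\in V^0.
\end{equation}

\smallskip\noindent{\it Step 3: mixed derivatives.} We claim that
\begin{equation}\label{mixed}
\partial_u\partial_{u'}F_X=0, \qquad\forall X\in\mg^+,\; u,u'\in V^-.
\end{equation}
Suppose not. The $X\in\mg^+$ which satisfy this equation for all $u,u'$ form an $\lgo$-submodule, so only $X=0$ does. For $v\in V^0$ and $q\in U$, define an operator $L_{v,q}$ on $\mg^+$ by $L_{v,q}X:=\sigma_q(Xv)$. For $u\in V^-$ we have, by \eqref{sym},
\begin{equation}\label{move}
\partial_uF_{L_{v,q}X}=\partial_u\partial_{Xv}q=\partial_{Xv}F_{\sigma_q(u)}=\partial_{\sigma_q(u)v}F_X.
\end{equation}
If $L=L_{v,q}$ and $L'=L_{v',q'}$, then by using \eqref{move} twice we obtain
$$
\partial_u\partial_{u'}F_{LL'X}=\partial_{\sigma_q(u)v}\,\partial_{\sigma_{q'}(u')v'}F_X=\partial_u\partial_{u'}F_{L'LX},
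$$
and therefore $LL'=L'L$. The map $(v,q)\mapsto L_{v,q}$ is $\lgo$-equivariant, so these commuting operators span a space normalized by $\lgo$. By the invariance lemma used in the proof of Lie's theorem, any joint eigenspace is $\lgo$-invariant, and hence equals $\mg^+$. Thus
$$
\sigma_q(Xv)=\ell^+(v,q)X, \qquad\forall X\in\mg^+,
$$
for an $\lgo$-invariant bilinear form $\ell^+$ on $V^0\times U$. This form is nonzero, since $X_\alpha:V_0\longrightarrow V_\alpha$ is onto by the representation theory of $\slg_2$, and $\sigma_Q(V_\alpha)\ne 0$. As $U$ is irreducible, $\ell^+(\cdot,q)\ne 0$ for every $q\ne 0$. By complex conjugation, $\sigma_q(Yv)=\ell^-(v,q)Y$ for all $Y\in\mg^-$, where $\ell^-$ has the same property.

Now let $v\in V^0$ be arbitrary. Since $\dim U>1$, there is a nonzero $q\in U$ with $\ell^+(v,q)=0$, and then a $w\in V^0$ with $\ell^-(w,q)=1$. Hence
$$
\partial_{Xv}F_Y=\partial_{Xv}\partial_{Yw}q=\ell^+(v,q)\,\partial_{Yw}F_X=0, \qquad\forall X\in\mg^+,\; Y\in\mg^-.
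$$
It follows that all the terms in \eqref{move} vanish, for every $v$ and $q$. By choosing these so that $L_{v,q}=I$, we get $\partial_uF_X=0$ for all $u\in V^-$ and $X\in\mg^+$. This contradicts our assumption and proves \eqref{mixed}.

In view of \eqref{dQ}, no monomial of $Q$ is divisible by $x_\alpha x_{-\alpha}^2$. The same argument for $-\alpha$ excludes $x_\alpha^2x_{-\alpha}$.

\smallskip\noindent{\it Step 4: pure powers.} Write $V=V'\oplus V''$, where $V':=\bigoplus_{i\in\ZZ}V_{i\alpha}$ and $V''$ is the sum of the other weight spaces. Let $F^{(a)}$ be the part of a polynomial $F$ which is homogeneous of degree $a$ in $V'$. Since $\tg$ and $X_{\pm\alpha}$ preserve $V'$ and $V''$, they commute with $F\mapsto F^{(a)}$.

Let $a\geq 2$. The polynomial $Q$ depends on $V'$ only through $x_{\pm\alpha}$, so by Step 3,
$$
(a+1)\,Q^{(a+1)}=x_\alpha^{a+1}Q_++x_{-\alpha}^{a+1}Q_-
$$
for some polynomial maps $Q_\pm:V''\longrightarrow W$. By \eqref{dQ}, $X_{\pm\alpha}\cdot P^{(a)}=x_{\pm\alpha}^aQ_\pm$. Since $[X_\alpha,X_{-\alpha}]\in\tg$ annihilates $P^{(a)}$,
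$$
X_{-\alpha}\cdot(x_\alpha^aQ_+)=X_\alpha\cdot(x_{-\alpha}^aQ_-).
$$
The left-hand side depends on $V'$ only through the components in $V_\alpha\oplus V_{2\alpha}$, and the right-hand side only through those in $V_{-\alpha}\oplus V_{-2\alpha}$. Both have degree $a>0$ in $V'$, so both vanish. But $x_{\pm\alpha}^aQ_\pm$ has weight $\pm\alpha$, and $X_{\mp\alpha}$ is injective on vectors of weight $\pm\alpha$ in any finite-dimensional module. Thus $Q_\pm=0$. We conclude that $Q$ has degree at most $2$ in $V'$, and in particular in $x_\alpha$.
\end{proof}

\begin{proposition}\label{drop}
If $0\leq j\leq k$, $\ggo_{j+1}\ne\ggo_j$ and $j+1>4\log_3n$, then
$$
\rank\ggo_{j+1}<\rank\ggo_{j-1}.
$$
\end{proposition}

\begin{proof}
Otherwise, a maximal abelian subalgebra $\tg$ of $\ggo_{j+1}$ is also maximal abelian in $\ggo_{j-1}$. We apply Lemma \ref{key} to $\ggo=\ggo_{j-1}$, $\hg=\ggo_j$ and $P=P_j$. By Lemma \ref{closed}, $\hg\cdot P_{j+1}=\mca_{j+1}$ is a nonzero subspace of $\eca$.

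Let $\Omega=\sum Y_i^2$, where $\{Y_i\}$ is a basis of $\hg$ which is orthonormal for an invariant inner product. On $\pca_{j+1}$, the operator $\Omega$ is self-adjoint, it commutes with $\hg$, and its kernel is the space of $\hg$-invariants. Hence $\Omega\cdot P_{j+1}$ belongs to $\eca$ and is annihilated by $\tg$ but not by $\hg$. Let $Q\in\eca$ be the polynomial provided by Lemma \ref{key}.

Choose a nonzero scalar component of $Q$, and let $x_1^{a_1}\cdots x_n^{a_n}$ be its leading monomial in the lexicographic order. Thus $a_i\leq 2$ and $\sum a_i=j+1$. The derivatives $\partial_1^{b_1}\cdots\partial_n^{b_n}$ of this component, $0\leq b_i\leq a_i$, have distinct leading monomials, so the corresponding derivatives of $Q$ are linearly independent. By Lemma \ref{closed}, all of them except $Q$ itself lie in the complexification of $\mca_0\oplus\dots\oplus\mca_j$, whose dimension is at most $\dim\sog(V)$. Since $a+1\geq 3^{a/2}$ for $a=0,1,2$, we obtain
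$$
3^{(j+1)/2}\leq\prod_{i=1}^n(a_i+1)\leq 1+\tfrac{n(n-1)}{2}\leq n^2,
$$
which contradicts $j+1>4\log_3n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The lower bound follows from Theorem \ref{main2}. For the upper bound, let
$$
j_0:=\lfloor 4\log_3n\rfloor, \qquad k:=j_0+2\lfloor n/2\rfloor\leq n+4\log_3n,
$$
and let $M$ be curvature homogeneous up to order $k$. Suppose that all the inclusions $\ggo_0\supset\dots\supset\ggo_k$ are strict. Proposition \ref{drop} then applies to the $\lfloor n/2\rfloor$ indices $j=j_0,j_0+2,\dots,k-2$, and gives
$$
\rank\ggo_{k-1}\leq\rank\ggo_{j_0-1}-\lfloor n/2\rfloor\leq 0.
$$
Thus $\ggo_{k-1}=0=\ggo_k$, a contradiction. The Singer invariant of $M$ is therefore at most $k-1$, and $M$ is locally homogeneous by Theorem \ref{singer}. The last assertion follows as well, since a locally homogeneous manifold is curvature homogeneous up to any order.
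\end{proof}

\begin{thebibliography}{MMMM}

\bibitem[BKV]{BKV} {\sc E. Boeckx, O. Kowalski, L. Vanhecke}, Riemannian manifolds of conullity two, World Scientific, 1996.

\bibitem[BLS]{BLS} {\sc T. Burness, M. Liebeck, A. Shalev}, The length and depth of compact Lie groups, {\it Math. Z.} {\bf 294} (2020), 1457--1476.

\bibitem[E]{Ebn} {\sc D. Ebin}, The manifold of Riemannian metrics, {\it Proc. Sympos. Pure Math.} {\bf 15} (1970), 11--40.

\bibitem[FKM]{FKM} {\sc D. Ferus, H. Karcher, H. F. M\"unzner}, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, {\it Math. Z.} {\bf 177} (1981), 479--502.

\bibitem[Gi]{Glk} {\sc P. Gilkey}, The geometry of curvature homogeneous pseudo-Riemannian manifolds, Imperial College Press, 2007.

\bibitem[GN]{GlkNkc} {\sc P. Gilkey, S. Nik\v{c}evi\'c}, Complete $k$-curvature homogeneous pseudo-Riemannian manifolds, {\it Ann. Global Anal. Geom.} {\bf 27} (2005), 87--100.

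\bibitem[Gr]{Grm} {\sc M. Gromov}, Partial differential relations, Springer, 1986.

\bibitem[KTV1]{KTV1} {\sc O. Kowalski, F. Tricerri, L. Vanhecke}, Curvature homogeneous Riemannian manifolds, {\it J. Math. Pures Appl.} {\bf 71} (1992), 471--501.

\bibitem[KTV2]{KTV2} {\sc O. Kowalski, F. Tricerri, L. Vanhecke}, Curvature homogeneous spaces with a solvable Lie group as homogeneous model, {\it J. Math. Soc. Japan} {\bf 44} (1992), 461--484.

\bibitem[LW]{LW} {\sc J. Lauret, C. Will}, On the symplectic curvature flow for locally homogeneous manifolds, {\it J. Symplectic Geom.} {\bf 15} (2017), 1--49.

\bibitem[M]{Msr} {\sc C. Meusers}, High Singer invariant and equality of curvature, {\it Bull. Belg. Math. Soc. Simon Stevin} {\bf 9} (2002), 491--502.

\bibitem[NT]{NclTrc} {\sc L. Nicolodi, F. Tricerri}, On two theorems of I. M. Singer about homogeneous spaces, {\it Ann. Global Anal. Geom.} {\bf 8} (1990), 193--209.

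\bibitem[Sc]{Sch} {\sc H. R. Schwarz}, Ein Verfahren zur Stabilit\"atsfrage bei Matrizen-Eigenwertproblemen, {\it Z. Angew. Math. Phys.} {\bf 7} (1956), 473--500.

\bibitem[Se]{Skg} {\sc K. Sekigawa}, On some $3$-dimensional curvature homogeneous spaces, {\it Tensor (N.S.)} {\bf 31} (1977), 87--97.

\bibitem[SSV]{SSV} {\sc K. Sekigawa, H. Suga, L. Vanhecke}, Curvature homogeneity for four-dimensional manifolds, {\it J. Korean Math. Soc.} {\bf 32} (1995), 93--101.

\bibitem[Si]{Sng} {\sc I. M. Singer}, Infinitesimally homogeneous spaces, {\it Comm. Pure Appl. Math.} {\bf 13} (1960), 685--697.

\bibitem[T]{Tkg} {\sc H. Takagi}, On curvature homogeneity of Riemannian manifolds, {\it T\^ohoku Math. J.} {\bf 26} (1974), 581--585.

\bibitem[TV]{TrcVnh} {\sc F. Tricerri, L. Vanhecke}, Curvature homogeneous Riemannian manifolds, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 22} (1989), 535--554.

\bibitem[VZ]{VrdZll} {\sc L. Verdiani, W. Ziller}, Curvature homogeneous manifolds in dimension $4$, {\it J. Geom. Anal.} {\bf 31} (2021), 8036--8062.

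\bibitem[W]{Wll} {\sc H. S. Wall}, Polynomials whose zeros have negative real parts, {\it Amer. Math. Monthly} {\bf 52} (1945), 308--322.

\end{thebibliography}
\end{document}
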